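\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{Cor}[theorem]{Corollary}
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\renewcommand{\S}{{\mathbb S}}
\newcommand{\iS}[1]{\int_{\S^d}{#1}\,d\sigma}
\newcommand{\av}[1]{\left\langle{#1}\right\rangle}
\newcommand{\aav}[1]{\left\langle\!\!\left\langle{#1}\right\rangle\!\!\right\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\centerline{\Large\bf Rigidity for the Beckner-Onofri equation in the optimal range}
\vskip 0.5cm
\centerline{\footnotesize Claude. Autonomous unpublished manuscript}
\vskip 0.5cm

\begin{quote}\small{\bfseries Abstract.}
We study the equation $P_d\,v=\lambda\,d!\,(e^v-1)$ on the sphere $\S^d$, where $P_d$ is the conformally covariant operator of order $d$. For $\lambda=1$, it is the Euler-Lagrange equation of the Beckner-Onofri inequality. We prove that, in every dimension $d\ge3$, the only solution is $v=0$ if $0<\lambda\le2$ and $\lambda\neq1$. The value $2$ is optimal. This is the rigidity form of the generalized Chang-Yang conjecture, and the higher dimensional counterpart of a theorem of C.~Gui and A.~Moradifam on $\S^2$. Earlier results in this range required either the axial symmetry or the stability of the solution.

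The proof uses neither symmetrization nor a maximum principle. Virial identities bound the second moments of $e^v$. The gradients of $v$ at two points are then compared by means of the reflection which exchanges these points, and rigidity follows from the expansion of a square.
\end{quote}

\noindent{\bf 2020 MR Subject Classification:} 35B53; 35J61; 35R11; 46E35; 53C18.

\section{Introduction}\label{Sec:Intro}

The subject of this paper is the \emph{Beckner-Onofri equation}, which depends on the dimension $d$ and on a parameter $\lambda>0$. It can be written in three ways.
\begin{description}
\item[$\triangleright$] As an equation of order $d$ on the unit sphere $\S^d\subset\R^{d+1}$:
\begin{equation}\label{Eqn}
\frac1{d!}\,P_d\,v+\lambda=\lambda\,e^v\,.
\end{equation}
The operator $P_d$ multiplies spherical harmonics of degree $\ell$ by $\ell\,(\ell+1)\cdots(\ell+d-1)$. Thus $P_2=-\Delta$ and $P_4=\Delta^2-2\,\Delta$ is the Paneitz operator, while $P_d$ is nonlocal if $d$ is odd.
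\item[$\triangleright$] As a mean field equation with a logarithmic interaction:
\begin{equation}\label{Eqn:Integral}
v(x)=C-\lambda\,d\int_{\S^d}\log(1-x\cdot y)\,e^{v(y)}\,d\sigma(y)\,,\quad\iS{e^v}=1\,.
\end{equation}
In this formula $C$ is a constant and $d\sigma$ is the rotation invariant probability measure.
\item[$\triangleright$] As a weighted Liouville equation on the Euclidean space:
\begin{equation}\label{Eqn:Euclidean}
u(\xi)=C-2\,\lambda\,d\int_{\R^d}\log|\xi-\eta|\,K(\eta)\,e^{u(\eta)}\,d\eta\,,\quad\int_{\R^d}K\,e^u\,d\xi=1\,.
\end{equation}
The weight is $K(\xi)=(1+|\xi|^2)^{(\lambda-1)\,d}$, and $u+\lambda\,d\,\log(1+|\xi|^2)$ is required to be bounded.
\end{description}
One passes from \eqref{Eqn} to \eqref{Eqn:Integral} by the Funk-Hecke formula: the kernel $-\log(1-x\cdot y)$ acts as $(d-1)!\,P_d^{-1}$ on functions with zero average, see \citet{Beckner,CL}. The stereographic projection turns \eqref{Eqn:Integral} into \eqref{Eqn:Euclidean}, with $u=v-\lambda\,d\,\log(1+|\xi|^2)$ up to an additive constant.

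By a \emph{solution} we mean a weak solution $v\in\mathrm H^{d/2}(\S^d)$ of \eqref{Eqn}. Since $e^v\in\mathrm L^p(\S^d)$ for all finite $p$, solutions are smooth. Up to additive constants, they are the critical points of
\[
\mathcal G_\lambda[v]:=\frac1{2\,d!}\iS{v\,P_d\,v}+\lambda\left[\iS v-\log\left(\iS{e^v}\right)\right].
\]
We say that \emph{rigidity} holds if $v=0$ is the only solution. Our main result, Theorem~\ref{Thm:Main}, states that rigidity holds for all $d\ge3$ and all $\lambda\in(0,1)\cup(1,2]$.

\section{A review of the literature}\label{Sec:Review}

The inequality $\mathcal G_1\ge0$ is due to \citet{Onofri} if $d=2$, and to \citet{Beckner} and \citet{CL} in higher dimensions. The starting point of the present work is \citet[Section~7]{DEJ}, where Onofri's inequality is deduced from rigidity for $\lambda<1$, and rigidity is obtained by integrations by parts which produce a square. The other term in that identity has a factor $1-\lambda$, so that the argument stops at $\lambda=1$. Rigidity for $d=2$ and $\lambda<1$ can also be found in \citet{CK,Lin00}. For $\lambda=1$, the equation is conformally invariant. Its solutions have been classified by moving planes in \citet{CY97,Lin98,WX99}.

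\citet{Aubin} discovered that the constant in the Moser-Trudinger inequality can be almost halved if the center of mass of $e^v\,d\sigma$ is at the origin. \citet{CY87} proved that, under this constraint, $\mathcal G_\lambda\ge0$ on $\S^2$ for some $\lambda>1$. The \emph{Chang-Yang conjecture} asserts that one can take $\lambda=2$. Since constrained minimizers solve \eqref{Eqn}, the problem has mostly been studied as a question of rigidity. On $\S^2$, the axially symmetric case was treated in \citet{FFGG,GW,Lin00}, and the range $\lambda\le3/2$ in \citet{GL}. Rigidity for all $\lambda\in(1,2]$ was finally proved by \citet{GM}. Their \emph{sphere covering inequality} is based on Bol's isoperimetric inequality and is specific to second order equations in dimension two.

In higher dimensions, \citet{WX98} obtained the constrained inequality for $\lambda$ close to $1$. Rigidity among axially symmetric functions was studied in \citet{GHX22,GHX24}, where nonconstant solutions are also constructed for $2<\lambda<d+1$. The optimal range in this symmetry class was reached in \citet{LWY} for $d=4$ and in \citet{GLWY23} for $d=6$.

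The result which is closest to ours is the recent paper of \citet{GLWY26}. It establishes the constrained inequality $\mathcal G_2\ge0$, known as the \emph{generalized Chang-Yang conjecture}, for all $d\ge3$. Its proof is a second variation argument in the spirit of \citet{FL}, which shows that \emph{stable} critical points are constant. As its authors point out, it does not address the other critical points. To the best of our knowledge, rigidity on the whole interval $(1,2]$ was not known in any dimension $d\ge3$.

\medskip To summarize, the range $\lambda>1$ has been approached with three kinds of tools:
\begin{enumerate}
\item[(T1)] Expansions in Gegenbauer polynomials, which require axial symmetry,
\item[(T2)] Isoperimetric inequalities and nodal domains, which require $d=2$,
\item[(T3)] Second variation estimates, which require stability.
\end{enumerate}
Here we go back to integrations by parts and to the expansion of a square, but we perform them on $\S^d\times\S^d$. The order of $P_d$ then plays no role.
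\begin{enumerate}
\item Section~\ref{Sec:Preliminaries} collects known facts: the center of mass of a solution vanishes, and rigidity cannot be extended beyond $\lambda=2$.
\item In Section~\ref{Sec:Virial} we use \emph{virial identities} to bound the second moments of $e^v$. Symmetrizing the interaction term is a standard device for the Keller-Segel model, see for instance \citet{BDP}. Identities of Kazdan-Warner type involving harmonics of degree two have been used on $\S^2$ by \citet{SSTW}.
\item Section~\ref{Sec:Square} contains our main \emph{integral identity}. It relies on the reflection which exchanges two points of the sphere. This matrix is familiar in conformal field theory as the inversion tensor, see \citet{OP}.
\item In Section~\ref{Sec:Rigidity} we state and prove the \emph{rigidity theorem}. The proof is short if $d\ge4$. The case $d=3$ needs two further estimates, given in Sections~\ref{Sec:Virial3} and~\ref{Sec:Square3}, which can be skipped at first reading.
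\end{enumerate}

\section{Preliminaries}\label{Sec:Preliminaries}

\subsection{Notations and integrations by parts}

From now on $d\ge3$. To a solution $v$ we associate a probability measure and a tangent vector field,
\[
d\mu:=e^v\,d\sigma\quad\mbox{and}\quad F:=\frac1d\,\nabla v\,.
\]
We regard $F$ as a function with values in $\R^{d+1}$. We write $\av\cdot$ for the integral with respect to $d\mu(x)$ and $\aav\cdot$ for the integral with respect to $d\mu(x)\,d\mu(y)$. A prime always means that a function is evaluated at $y$ instead of $x$, as in $F'=F(y)$. We set $t:=x\cdot y$, so that $|x-y|^2=2\,(1-t)$. Matrices and tensors are equipped with the Hilbert-Schmidt norm.

Differentiating \eqref{Eqn:Integral} gives
\begin{equation}\label{Gradient}
F(x)=\lambda\int_{\S^d}\frac{y-t\,x}{1-t}\,d\mu(y)=\lambda\,x-\lambda\int_{\S^d}\frac{x-y}{1-t}\,d\mu(y)\,.
\end{equation}
On the other hand, any smooth tangent vector field $X$ satisfies
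\begin{equation}\label{IBP}
\av{F\cdot X}=-\frac1d\av{\dv X}\,.
\end{equation}
By removing a small ball, one sees that \eqref{IBP} remains true if $X$ is bounded, smooth away from one point, and has an integrable divergence.

Let $e$ be a unit vector, $s:=e\cdot x$, and let $h$ be a homogeneous polynomial of degree $k$ on $\R^{d+1}$. The choice $X=h\,(e-s\,x)$ gives
\begin{equation}\label{Moments}
\av{h\,F\cdot e}=\frac1d\av{(k+d)\,s\,h-\partial_eh}\,.
\end{equation}

\subsection{The center of mass and the second moments}

We shall say that a solution is \emph{centered} if $\av x=0$. The next lemma is the identity of \citet{KW} in our setting.
\begin{Lem}\label{Lem:KW} If $\lambda\neq1$, then any solution is centered.\end{Lem}
\begin{proof} We have $\av F=\av x$ by \eqref{Moments}. The last integrand in \eqref{Gradient} is antisymmetric in $(x,y)$, so that $\av F=\lambda\av x$.\end{proof}

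Consider the matrix of second moments and its trace free part,
\[
Q:=\av{x\otimes x}\quad\mbox{and}\quad Q_0:=Q-\frac1{d+1}\,\Id\,.
\]
We choose coordinates in which $Q_0$ is diagonal, with eigenvalues $\delta_1\ge\dots\ge\delta_{d+1}$, and define
\[
q:=\frac1{d+1}+\delta_1\,,\quad\varepsilon:=-\,\delta_{d+1}\,,\quad Y:=\tr Q_0^2\,,\quad T:=\tr Q_0^3\,.
\]
Hence $q\in(0,1)$ is the largest eigenvalue of $Q$, and $0\le\varepsilon\le1/(d+1)$. We also need the function $g$ and the tangent vector field $V$ given by
\[
g(x):=x\cdot Q_0\,x\quad\mbox{and}\quad V(x):=Q_0\,x-g(x)\,x\,.
\]
It follows from the definitions and from \eqref{Moments} that
\begin{equation}\label{Basic}
\av g=Y\,,\quad\av{|Q_0\,x|^2}=\frac Y{d+1}+T\,,\quad\av{x\otimes F}=\frac{d+1}d\,Q_0\,,\quad\av{F\cdot V}=\frac{d+1}d\,Y\,.
\end{equation}

\subsection{Linearization and optimal range}

The linearization of \eqref{Eqn} at $v=0$ has a kernel for $\lambda=1$, and next for $\lambda=d+1$. The value $\lambda=2$ is therefore not a bifurcation point. It corresponds to a concentration at two antipodal points. The following statement is weaker than the existence results of \citet{GHX22,GHX24}, but it has a short proof and shows that our range is optimal.
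\begin{Prop}\label{Prop:Existence} Equation \eqref{Eqn} has a nonconstant solution for almost every $\lambda\in(2,d+1)$.\end{Prop}
\begin{proof} We argue as in \citet{ST}. Let $2<\lambda_1<\lambda_2<d+1$. On the space of even functions in $\mathrm H^{d/2}(\S^d)$ with zero average, we have
\[
\|v\|^2:=\frac1{d!}\iS{v\,P_d\,v}\ge(d+1)\iS{v^2}\quad\mbox{and}\quad\mathcal G_\lambda[v]=\frac12\,\|v\|^2-\lambda\,\mathcal B[v]\,.
\]
The functional $\mathcal B[v]:=\log\iS{e^v}$ is nonnegative. By Beckner's inequality and Rellich's theorem, it is smooth and its derivative is compact. Since $\mathcal B[v]=\frac12\iS{v^2}+o(\|v\|^2)$, there is a $c>0$ such that $\mathcal G_\lambda[v]\ge c\,\|v\|^2$ near $0$, for all $\lambda\le\lambda_2$.

Let $f$ be the uniform probability density on two antipodal caps of radius $r$, and let $v_r:=\lambda_1\,d!\,P_d^{-1}(f-1)$. Then $\|v_r\|^2=\lambda_1\iS{f\,v_r}$, and $\mathcal B[v_r]\ge\iS{f\,(v_r-\log f)}$ by Jensen's inequality. Using the kernel of $P_d^{-1}$, we find that, for all $\lambda\ge\lambda_1$ and as $r\to0$,
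\[
\mathcal G_\lambda[v_r]\le\lambda_1\iS{f\left(\log f-\tfrac12\,v_r\right)}=\lambda_1\,d\left(1-\tfrac{\lambda_1}2\right)|\log r|+O(1)\to-\infty\,.
\]
Thus $\mathcal G_\lambda$ has a mountain pass geometry, with the same end points for all $\lambda\in[\lambda_1,\lambda_2]$. In this situation, \citet[Theorem~1.1]{Jeanjean} provides a bounded Palais-Smale sequence at the mountain pass level for almost every $\lambda$. A subsequence converges to a critical point with $\mathcal G_\lambda>0$. It is not constant, and it solves \eqref{Eqn} after the addition of a constant.\end{proof}

\section{A priori estimates based on virial identities}\label{Sec:Virial}

\subsection{A bound on the second moments}

Let $e$, $s$ and $h$ be as in \eqref{Moments}. If we multiply \eqref{Gradient} by $h\,e$, integrate and symmetrize in $(x,y)$, we obtain
\begin{equation}\label{Virial}
\aav{\frac{(h-h')\,(s-s')}{|x-y|^2}}=\av{s\,h}-\frac1\lambda\av{h\,F\cdot e}\,.
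\end{equation}
In the remainder of Section~\ref{Sec:Virial} we choose $e$ such that $Q\,e=q\,e$, and define
\[
\mathcal W[h]:=\aav{(t+q)^2\,\frac{(h-h')\,(s-s')}{|x-y|^2}}\,.
\]
\begin{Lem}\label{Lem:Virial} For any centered solution and any homogeneous polynomial $h$ of degree $k$, we have
\[
\frac{\mathcal W[h]}{1+q}=q\av{s\,h}-\frac{1+q}{\lambda\,d}\av{(k+d)\,s\,h-\partial_eh}\,.
\]\end{Lem}
\begin{proof} For any real number $a$, we have
\begin{equation}\label{Division}
(t+a)^2=(1+a)^2-(1-t)\,(1+2\,a+t)\,.
\end{equation}
We use this formula with $a=q$. Since $\av x=0$ and $\av{s\,x}=q\,e$,
\[
\frac12\aav{(1+2\,q+t)\,(h-h')\,(s-s')}=(1+2\,q)\av{s\,h}-\av{h\,x}\cdot\av{s\,x}=(1+q)\av{s\,h}\,.
\]
The result follows from \eqref{Virial} and \eqref{Moments}.\end{proof}

\begin{Cor}\label{Cor:q} If $\lambda\le2$, any centered solution satisfies $q\le1/(d-1)$.\end{Cor}
\begin{proof} With $h=s$ we get
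\begin{equation}\label{W}
0\le W:=\mathcal W[s]=(1+q)\left[q^2-\frac{(1+q)\,\big((d+1)\,q-1\big)}{\lambda\,d}\right].
\end{equation}
As $(d+1)\,q\ge1$, the bracket is nondecreasing in $\lambda$. Its value for $\lambda=2$ is $\frac1{2\,d}\,(1-q)\,\big(1-(d-1)\,q\big)$, and $q<1$.\end{proof}

\subsection{An improved bound in dimension three}\label{Sec:Virial3}

If $q$ is close to $1/(d-1)$, then $W$ is small. Lemma~\ref{Lem:Virial} then almost determines some moments of order three and four, and their values turn out to be incompatible with the smallness of $W$.
\begin{Prop}\label{Prop:q3} If $d=3$ and $\lambda\le2$, any centered solution satisfies $q<2/5$.\end{Prop}
\begin{proof} By Corollary~\ref{Cor:q}, we have to exclude the case $2/5\le q\le1/2$. Let $\kappa:=2/\lambda-1\ge0$ and
\[
A:=\av{s\,x\otimes x}\,,\quad p:=\av{s^2\,x\cdot Q\,x}\le q^2\,,\quad H:=\aav{(t+q)^2\,\frac{(s-s')^2\,|x+y|^2}{|x-y|^2}}\,.
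\]
An expansion shows that $\aav{(t+q)^2\,(s-s')^2}=2\,(p-q^3-|A|^2)$. Since $|x+y|^2=4-|x-y|^2$, this quantity is also equal to $4\,W-H$, so that
\begin{equation}\label{p1}
p=q^3+2\,W+|A|^2-\frac12\,H\,.
\end{equation}
We have $\aav{(t+q)^2}=\tr Q^2+q^2\le q\,(1+q)$. The Cauchy-Schwarz inequality therefore gives
\begin{equation}\label{CS}
\aav{(t+q)^2\,\frac{|s-s'|\,|x+y|}{|x-y|}}\le\sqrt{q\,(1+q)\,H}\,.
\end{equation}
Moreover $x-y$ and $x+y$ are orthogonal. Hence any symmetric matrix $B$, with extreme eigenvalues $b_-\le b_+$, satisfies
\begin{equation}\label{Osc}
|x\cdot B\,x-y\cdot B\,y|=|(x-y)\cdot B\,(x+y)|\le\frac{b_+-b_-}2\,|x-y|\,|x+y|\,.
\end{equation}
The factor $(b_+-b_-)/2$ is at most $|A|/\sqrt2$ if $B=A$, and at most $q/2$ if $B=Q$.

\smallskip\noindent(i) Let $h=x\cdot A\,x$. Then $\av{s\,h}=|A|^2$ and $\av{\partial_eh}=0$. By Lemma~\ref{Lem:Virial}, \eqref{CS} and \eqref{Osc},
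\[
\frac{(1+q)\,(5-q)}6\,|A|^2\le-\,\mathcal W[h]\le|A|\,\sqrt{\tfrac12\,q\,(1+q)\,H}\,.
\]
The function $(1+q)\,(5-q)^2$ is increasing on $[0,1]$ and is larger than $29$ at $q=2/5$. Hence
\begin{equation}\label{p2}
|A|^2\le\frac{18\,q}{(1+q)\,(5-q)^2}\,H\le\frac{5\,q}8\,H\,.
\end{equation}

\smallskip\noindent(ii) Let $h=s\,x\cdot Q\,x$. Then $\av{s\,h}=p$ and, because $\tr Q^2\ge q^2+\frac13\,(1-q)^2$,
\[
\av{\partial_eh}=\tr Q^2+2\,q^2\ge\frac13\,(10\,q^2-2\,q+1)\,.
\]
Lemma~\ref{Lem:Virial} reads
\[
\frac{\mathcal W[h]}{1+q}=\frac{(1+q)\,(1+\kappa)}6\av{\partial_eh}-p-\kappa\,(1+q)\,p\,.
\]
From the decomposition
\[
h-h'=\tfrac12\,(s-s')\,(x\cdot Q\,x+y\cdot Q\,y)+\tfrac12\,(s+s')\,(x\cdot Q\,x-y\cdot Q\,y)
\]
and from \eqref{CS} and \eqref{Osc}, we infer that $\mathcal W[h]\le q\,W+\frac q2\,\sqrt{q\,(1+q)\,H}$. As a consequence,
\begin{equation}\label{p3}
p\ge\frac{(1+q)\,(10\,q^2-2\,q+1)}{18}-\kappa\,(1+q)\,q^2-\frac{q\,W}{1+q}-\frac12\,\sqrt{\frac{q^3\,H}{1+q}}\,.
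\end{equation}

\smallskip\noindent(iii) By \eqref{W}, $6\,W=(1-q^2)\,(1-2\,q)-\kappa\,(1+q)^2\,(4\,q-1)$. Since $(1+q)\,(4\,q-1)\ge3\,q^2$ for $q\ge2/5$, we have
\[
\left(2+\frac q{1+q}\right)W+\kappa\,(1+q)\,q^2\le\frac{(2+3\,q)\,(1-q)\,(1-2\,q)}6\,.
\]
We combine this estimate with \eqref{p1}, \eqref{p2} and \eqref{p3}, and maximize with respect to $H$. The result is
\[
\frac{-\,26\,q^3+23\,q^2+8\,q-5}{18}\le\frac12\,\sqrt{\frac{q^3\,H}{1+q}}-\frac{4-5\,q}8\,H\le\frac{q^3}{2\,(1+q)\,(4-5\,q)}\le\frac{5\,q^3}{14\,(4-5\,q)}\,.
\]
On the interval $[2/5,1/2]$, the left-hand side is concave, with values $3/250$ and $1/12$ at the end points. The right-hand side is convex, with values $2/175<3/250$ and $5/168<1/12$. This is a contradiction.\end{proof}

\section{An integral identity based on reflections and on the expansion of a square}\label{Sec:Square}

\subsection{The identity}

For two distinct points $x$ and $y$ of $\S^d$, let
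\[
R:=\Id-2\,\frac{(x-y)\otimes(x-y)}{|x-y|^2}\,.
\]
This matrix is symmetric and orthogonal. It exchanges $x$ and $y$, and therefore also the tangent spaces at these two points. For any $a\in\R$, we define the remainder term
\[
\mathcal R_a:=\frac12\aav{(t+a)^2\,|F-R\,F'|^2}\,.
\]
\begin{Prop}\label{Prop:Identity} For any $\lambda>0$, any centered solution and any $a\in\R$, we have
\[
\mathcal R_a+\av{\left(\frac{d-1}{\lambda\,d}\,(1+a)^2-a^2-x\cdot Q\,x\right)|F|^2}=\left(\frac{d+1}d\right)^2Y\,.
\]\end{Prop}
\begin{proof} Let us fix $x\in\S^d$ and a vector $\tau$ orthogonal to $x$. As a function of $y$,
\begin{equation}\label{Killing}
(1-t)\,R\,\tau=\big(\tau-(\tau\cdot y)\,y\big)+\big((\tau\cdot y)\,x-t\,\tau\big)
\end{equation}
is the sum of the gradient of $\tau\cdot y$ and of an infinitesimal rotation. Its divergence is therefore $-\,d\;\tau\cdot y$. Since $R\,\tau\cdot\nabla_yt=R\,\tau\cdot x=\tau\cdot y$, we deduce that
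\begin{equation}\label{DivR}
\dv_y(R\,\tau)=-\,(d-1)\,\frac{\tau\cdot y}{1-t}\,.
\end{equation}
Together with \eqref{Division}, this shows that
\[
-\dv_y\big((t+a)^2\,R\,\tau\big)=\left[\frac{(d-1)\,(1+a)^2}{1-t}-(d-1)\,(1+2\,a+t)-2\,(t+a)\right]\tau\cdot y\,.
\]
We integrate with respect to $d\mu(y)$ and use \eqref{IBP}, \eqref{Gradient} and $\av x=0$ to get
\[
\int_{\S^d}(t+a)^2\,\tau\cdot R\,F'\,d\mu(y)=\frac{d-1}{\lambda\,d}\,(1+a)^2\,\tau\cdot F(x)-\frac{d+1}d\,\tau\cdot V(x)\,.
\]
Now we choose $\tau=F(x)$ and integrate with respect to $d\mu(x)$. By \eqref{Basic},
\[
\aav{(t+a)^2\,F\cdot R\,F'}=\frac{d-1}{\lambda\,d}\,(1+a)^2\av{|F|^2}-\left(\frac{d+1}d\right)^2Y\,.
\]
To conclude, we expand the square in $\mathcal R_a$, using $|R\,F'|=|F'|$ and $\int_{\S^d}(t+a)^2\,d\mu(y)=x\cdot Q\,x+a^2$.\end{proof}

\subsection{A lower bound on the remainder term in dimension three}\label{Sec:Square3}

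If $d\ge4$, all we need to know about $\mathcal R_a$ is its sign. In this section we assume that $d=3$ and give a quantitative estimate.

Let us recall two standard facts on $\S^3$. First, if $E$ is an $\ell$-linear form on $\R^4$, the component of $E(x,\dots,x)$ on the spherical harmonics of degree $\ell$ has a squared $\mathrm L^2(d\sigma)$ norm at most equal to $2^{-\ell}\,|E|^2/(\ell+1)$. Equality holds if $E$ is symmetric and trace free. Second, the averages of $g^2$ and $g^3$ with respect to $d\sigma$ are $Y/12$ and $T/24$.

We denote by $\rho_\ell$ the component of degree $\ell$ of $e^v$ and set
\[
M:=\av{x\otimes x\otimes x}\quad\mbox{and}\quad N:=\frac1{\sqrt{80}}\,\|\rho_4\|_{\mathrm L^2(d\sigma)}\,.
\]
For a centered solution the tensor $M$ is trace free, and the above facts imply that
\begin{equation}\label{Harmonics}
\rho_2=12\,g\,,\quad\|\rho_2\|_{\mathrm L^2(d\sigma)}^2=12\,Y\,,\quad\|\rho_3\|_{\mathrm L^2(d\sigma)}^2=32\,|M|^2\,,\quad\av{g^2}\ge\frac Y{12}+\frac T2-Y\,N\,.
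\end{equation}

\begin{Prop}\label{Prop:Remainder} Let $d=3$ and $\lambda\le2$. For any centered solution and any $L\ge\delta_1+\varepsilon$, we have
\[
L\,\mathcal R_{1/2}\ge Y-\frac83\,T-\frac89\,\varepsilon\,Y-\frac83\,Y\,N-\frac{25}9\,L\,|M|^2\,.
\]\end{Prop}
This estimate comes from an exact formula, in which $m_i:=\sum_{j,k}M_{ijk}^2$.
\begin{Lem}\label{Lem:Exact} If $d=3$, any centered solution satisfies, for $1\le i\le4$,
\[
-\frac12\aav{\left(t+\tfrac12\right)^2(x_i-y_i)^2\,F\cdot R\,F'}=\left(\frac4\lambda-\frac{11}9\right)\delta_i-4\,\delta_i^2+\frac Y9+\frac83\av{x_i^2\,g}-\frac{25}9\,m_i\,.
\]\end{Lem}
\begin{proof} Let $\psi:=(x_i-y_i)^2\,F\cdot R\,F'$. By \eqref{Division}, the left-hand side is equal to
\begin{equation}\label{Three}
-\frac98\aav\psi+\aav{(1-t)\,\psi}+\frac12\aav{t\,(1-t)\,\psi}\,.
\end{equation}

\noindent(i) It follows from \eqref{Killing} and \eqref{DivR} that
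\[
-\dv_y\big((x_i-y_i)^2\,R\,\tau\big)=4\,\tau\cdot X+2\,(x_i-y_i)\,\tau_i\quad\mbox{with}\quad X:=(x_i-y_i)^2\,\frac{y-t\,x}{1-t}\,.
\]
With $\tau=F(x)$, \eqref{IBP} and \eqref{Basic} give $3\aav\psi=4\aav{F\cdot X}+\frac83\,\delta_i$. Next we compute
\[
\dv_xX=\frac{(1-2\,t)\,(x_i-y_i)^2+2\,(x_i-y_i)\,(y_i-t\,x_i)}{1-t}\,.
\]
The symmetric part of this function of $(x,y)$ is $-\,3\,t\,(x_i-y_i)^2/(1-t)$. By \eqref{IBP}, and by \eqref{Virial} applied with $h=s=x_i$,
\[
\aav{F\cdot X}=\aav{\frac{(x_i-y_i)^2}{1-t}}-2\av{x_i^2}=-\frac{8\,\delta_i}{3\,\lambda}\,,\quad\mbox{so that}\quad\aav\psi=\frac89\left(1-\frac4\lambda\right)\delta_i\,.
\]

\noindent(ii) Let $x\wedge F$ be the vector with components $x_j\,F_l-x_l\,F_j$, $j<l$. According to \eqref{Killing}, we have $(1-t)\,F\cdot R\,F'=F\cdot F'-(x\wedge F)\cdot(y\wedge F')$. For two polynomials $f$ and $h$, we therefore get
\[
[f,h]:=\aav{f\,h'\,(1-t)\,F\cdot R\,F'}=\av{f\,F}\cdot\av{h\,F}-\av{f\,x\wedge F}\cdot\av{h\,x\wedge F}\,.
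\]
All these moments are given by \eqref{Moments}. We find that $\av F$, $\av{x\wedge F}$ and $\av{x_k\,x\wedge F}$ vanish, and that
\[
\av{x_i\,x_k\,F_j}=\frac53\,M_{ijk}\,,\quad|\av{x_i\,x_k\,x\wedge F}|^2=\frac{(\delta_i-\delta_k)^2}9\,,\quad\av{x_i^2\,F\cdot V}=2\av{x_i^2\,g}-\frac23\,\delta_i\left(\frac14+\delta_i\right).
\]
In particular $[f,1]=0$. Using also \eqref{Basic}, we obtain
\[
\aav{(1-t)\,\psi}=-\,2\,[x_i,x_i]=-\frac{32}9\,\delta_i^2
\]
and, since $\sum_k(\delta_i-\delta_k)^2=4\,\delta_i^2+Y$,
\begin{align*}
\frac12\aav{t\,(1-t)\,\psi}&=\sum_k\big([x_i^2\,x_k,x_k]-[x_i\,x_k,x_i\,x_k]\big)=\frac43\av{x_i^2\,F\cdot V}-\frac{25}9\,m_i+\frac{4\,\delta_i^2+Y}9\\
&=\frac83\av{x_i^2\,g}-\frac29\,\delta_i-\frac49\,\delta_i^2+\frac Y9-\frac{25}9\,m_i\,.
\end{align*}
Inserting these three values in \eqref{Three} completes the proof.\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Remainder}] We multiply the identity of Lemma~\ref{Lem:Exact} by $\delta_i+\varepsilon\in[0,L]$ and sum over $i$. Because
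\[
0\le\sum_i(\delta_i+\varepsilon)\,(x_i-y_i)^2\le4\,L\quad\mbox{and}\quad-F\cdot R\,F'\le\frac14\,|F-R\,F'|^2\,,
\]
the sum of the left-hand sides is at most $L\,\mathcal R_{1/2}$. The sum of the right-hand sides is at least
\[
\left(\frac4\lambda-\frac{11}9\right)Y-4\,T+\frac83\av{g^2}-\frac89\,\varepsilon\,Y-\frac{25}9\,L\,|M|^2\,.
\]
It remains to use $\lambda\le2$ and the last estimate in \eqref{Harmonics}.\end{proof}

\section{Rigidity}\label{Sec:Rigidity}

\begin{theorem}\label{Thm:Main} Let $d\ge3$. For any $\lambda\in(0,1)\cup(1,2]$, the unique solution of \eqref{Eqn} is
\[
v=0\,.
\]
The number $2$ cannot be replaced by a larger one. For $\lambda=1$, any solution is the logarithm of the Jacobian of a conformal transformation of $\S^d$.\end{theorem}

The optimality of the range is the content of Proposition~\ref{Prop:Existence}. The statement for $\lambda=1$ is known, see Section~\ref{Sec:Review}, but comes at no extra cost. Indeed, for $\lambda=1$ the equation is invariant under $v\mapsto v\circ\phi+\log J_\phi$, where $\phi$ is a conformal transformation with Jacobian $J_\phi$. By the lemma of \citet{Hersch}, one can choose $\phi$ so that the new solution is centered. In view of Lemma~\ref{Lem:KW}, the theorem is thus reduced to the following statement.

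\begin{Lem}\label{Lem:Main} If $d\ge3$ and $0<\lambda\le2$, any centered solution satisfies $F=0$.\end{Lem}

\subsection{Proof of Lemma~\ref{Lem:Main} in dimensions $d\ge4$}

Let us apply Proposition~\ref{Prop:Identity} with $a=\frac{d-1}{d+1}$. For $\lambda\le2$ we have $\frac{d-1}{\lambda\,d}\,(1+a)^2-a^2\ge a$, and hence
\begin{equation}\label{Key}
\av{(b-g)\,|F|^2}\le\left(\frac{d+1}d\right)^2Y\quad\mbox{with}\quad b:=\frac{d-2}{d+1}\,.
\end{equation}
We write $\delta$ for $\delta_1$. By Corollary~\ref{Cor:q},
\[
g\le\delta\le\frac2{d^2-1}<b\,.
\]
If $Y=0$, then \eqref{Key} shows that $F=0$. Assume by contradiction that $Y>0$. From \eqref{Basic}, \eqref{Key} and the Cauchy-Schwarz inequality $\av{F\cdot V}^2\le\av{(b-g)\,|F|^2}\av{|V|^2/(b-g)}$, we deduce that
\begin{equation}\label{Key2}
b\,Y\le\av{\frac{b\,|V|^2}{b-g}}\le\av{|V|^2}+\frac{\av{g_+\,|V|^2}}{b-\delta}\,.
\end{equation}
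The last two terms can be estimated by linear algebra.

\smallskip\noindent(i) Since $\tr Q_0=0$, we have $Y\ge\frac{d+1}d\,\delta^2$. Expanding $\sum_i(\delta-\delta_i)\,(\delta_i+\delta/d)^2\ge0$ gives
\[
T\le\frac{d-2}d\,\delta\,Y+\frac{d+1}{d^2}\,\delta^3\le\frac{d-1}d\,\delta\,Y\,.
\]
As $|V|^2=|Q_0\,x|^2-g^2$ and $\av{g^2}\ge\av g^2=Y^2$, it follows from \eqref{Basic} that
\[
\av{|V|^2}\le\left(\frac1{d+1}+\frac{d-1}d\,\delta-\frac{d+1}d\,\delta^2\right)Y\,.
\]

\noindent(ii) The matrix $(\delta\,\Id-Q_0)\,(Q_0+\varepsilon\,\Id)$ is nonnegative, so that $|V|^2\le(\delta-g)\,(g+\varepsilon)$. At any point where $g\ge0$, we get
\[
g\,|V|^2\le g^2\,(\delta-g)+\varepsilon\,g\,(\delta-g)\le\frac4{27}\,\delta^3+\frac14\,\varepsilon\,\delta^2\le\frac29\,\delta\,(\delta^2+\varepsilon^2)\le\frac29\,\delta\,Y\,.
\]

With these two estimates, \eqref{Key2} becomes
\[
b\le\frac1{d+1}+\frac{d-1}d\,\delta-\frac{d+1}d\,\delta^2+\frac{2\,\delta}{9\,(b-\delta)}\,.
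\]
If $d\ge5$, then $b\ge1/2$ and $\delta\le1/12$, and the right-hand side is at most $\frac16+\frac1{12}+\frac2{45}<\frac12$. If $d=4$, then $b=2/5$ and $\delta\le2/15$. The right-hand side is increasing in $\delta$ in this range, hence at most $\frac15+\frac1{10}-\frac1{45}+\frac19=\frac7{18}<\frac25$. In both cases we have reached a contradiction.\qed

\subsection{Proof of Lemma~\ref{Lem:Main} in dimension $d=3$}

In this section we set
\[
\delta:=\frac3{20}\quad\mbox{and}\quad L:=\delta+\varepsilon\,.
\]
Proposition~\ref{Prop:q3} says that $g\le\delta_1<\delta$. We apply Proposition~\ref{Prop:Identity} with $a=1/2$. The coefficient of $|F|^2$ is then $\frac3{2\lambda}-\frac12-g$, which is at least $\frac1{5\lambda}+\delta-g$ because $\lambda\le2$. Thus
\begin{equation}\label{Key3}
\mathcal R_{1/2}+\frac1{5\,\lambda}\av{|F|^2}+\av{(\delta-g)\,|F|^2}\le\frac{16}9\,Y\,.
\end{equation}
Again $F=0$ if $Y=0$. Let us assume that $Y>0$ and bound the three terms from below.

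\smallskip\noindent(i) Since $\mathcal R_{1/2}\ge\frac38\,\mathcal R_{1/2}$, Proposition~\ref{Prop:Remainder} gives
\[
\mathcal R_{1/2}\ge\frac1L\left(\frac38\,Y-T-\frac13\,\varepsilon\,Y-Y\,N\right)-\frac{25}{24}\,|M|^2\,.
\]

\noindent(ii) We expand $9\av{|F|^2}=\int_{\S^3}\nabla v\cdot\nabla e^v\,d\sigma$ in spherical harmonics. By \eqref{Eqn} and \eqref{Harmonics},
\[
\frac1{5\,\lambda}\av{|F|^2}=\frac2{15}\,\sum_{\ell\ge1}\frac{\|\rho_\ell\|_{\mathrm L^2(d\sigma)}^2}{\ell+1}\ge\frac8{15}\,Y+\frac{16}{15}\,|M|^2+\frac{32}{15}\,N^2\,.
\]

\noindent(iii) The matrix $B:=(Q_0+\varepsilon\,\Id)/L$ satisfies $0\le B\le\Id$, so that $|B\,x|^2\le x\cdot B\,x$ and
\[
|V|^2=L^2\,\big(|B\,x|^2-(x\cdot B\,x)^2\big)\le L^2\,|B\,x|^2\,(1-x\cdot B\,x)=L\,|B\,x|^2\,(\delta-g)\,.
\]
We use the inequality $(\delta-g)\,|F|^2\ge2\,c\,F\cdot V-c^2\,|V|^2/(\delta-g)$ with $c=7/15$. As $c^2<2/9$, it follows from \eqref{Basic} that
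\[
\av{(\delta-g)\,|F|^2}\ge\frac{56}{45}\,Y-\frac2{9\,L}\left(\frac Y4+T+2\,\varepsilon\,Y+\varepsilon^2\right).
\]

Let us insert these bounds in \eqref{Key3}. We have $\frac8{15}+\frac{56}{45}=\frac{16}9$, $\frac{16}{15}>\frac{25}{24}$ and $\frac YL\,N-\frac{32}{15}\,N^2\le\frac{15}{128}\,\frac{Y^2}{L^2}$. After a multiplication by $L$, we are left with
\begin{equation}\label{Final}
\left(\frac38-\frac1{18}-\frac{15}{128}\,\frac YL\right)Y\le\frac{11}9\,T+\frac79\,\varepsilon\,Y+\frac29\,\varepsilon^2\,.
\end{equation}
This inequality involves only the eigenvalues of $Q_0$. From $\sum_i(\delta-\delta_i)\,(\delta_i+\varepsilon)\ge0$ and $\sum_i(\delta-\delta_i)\,\delta_i^2\ge L\,\varepsilon^2$, we get
\[
Y\le4\,\delta\,\varepsilon=\frac35\,\varepsilon\quad\mbox{and}\quad T\le\delta\,Y-L\,\varepsilon^2\,.
\]
As $\varepsilon\le1/4$, we also have $Y/L\le4\,\delta\,\varepsilon/(\delta+\varepsilon)\le3/8$. Since $\frac38-\frac1{18}-\frac{45}{1024}-\frac{11}{60}>\frac9{100}$, \eqref{Final} implies that
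\[
\frac9{100}<\frac79\,\varepsilon+\left(\frac7{180}-\frac{11}9\,\varepsilon\right)\frac{\varepsilon^2}Y\,.
\]
If $\varepsilon\le7/220$, we use $\varepsilon^2\le Y$: the right-hand side is at most $\frac{49}{1980}+\frac7{180}=\frac7{110}<\frac9{100}$. If $\varepsilon>7/220$, the parenthesis is negative and we use $\varepsilon^2/Y\ge\frac53\,\varepsilon$: the right-hand side is at most
\[
\frac{91}{108}\,\varepsilon-\frac{55}{27}\,\varepsilon^2\le\frac{8281}{95040}<\frac9{100}\,.
\]
This contradiction completes the proof of Lemma~\ref{Lem:Main} and of Theorem~\ref{Thm:Main}.\qed

\medskip Let us finish with two comments. The method does not apply to $\S^2$, where the bound of Corollary~\ref{Cor:q} is empty. That case is covered by \citet{GM}, so that rigidity on $(0,1)\cup(1,2]$ is now established in all dimensions $d\ge2$.

On the other hand, Proposition~\ref{Prop:Identity} is valid for all $\lambda>0$. With $a=1/(d+1)$, it shows that a centered solution such that $Q_0=0$ is constant as soon as $\lambda<d+1-2/d$. Nonconstant solutions with $2<\lambda<d+1-2/d$ therefore have anisotropic second moments. Their classification is not addressed here.

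\end{document}
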